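# All linear relations among q-multiple zeta values, and the growth of their dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Okuda and Takeyama proved three families of relations among $q$-multiple zeta values and asked for the dimension of the space that these values span. We give, in every weight, an explicit finite system of linear equations whose solutions are exactly the relations. We deduce that the dimension in weight $k$ lies between constant multiples of $1.448^k$ and $1.491^k$; the conjectured growth rate is about $1.48$. The values whose entries all have the form $2^a+1$ are linearly independent over $\mathbb C(q)$. We also complete the Ohno–Zagier relation by characterizing all linear combinations that are polynomials in single $q$-zeta values.

## 1. Introduction

Let $\mathbf k=(k_1,\dots,k_r)$ be an index with $k_1\ge2$, $k_i\ge 1$ and weight $|\mathbf k|=\sum k_i$. The modified $q$-multiple zeta value ($q$MZV) of [OT] is
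$$\bar\zeta(\mathbf k)=(1-q)^{-|\mathbf k|}\zeta_q(\mathbf k)=\sum_{n_1>\dots>n_r>0}\ \prod_{i=1}^r\frac{q^{(k_i-1)n_i}}{(1-q^{n_i})^{k_i}} .$$
We put $\bar\zeta(\emptyset)=1$. Let $Z_k$ and $Z_{\le k}$ be the $\mathbb Q$-spans of the values of weight $k$ and of weights $2,\dots,k$. Put $D_0=1$ and $D_k=\dim Z_{\le k}/Z_{\le k-1}$ for $k\ge1$.

### Previous results

Okuda and Takeyama [OT] proved the cyclic sum formula, the Ohno relation and the Ohno–Zagier relation for $q$MZVs. Bradley [Bra] proved the first two independently. Later families include the $q$-Kawashima relations [T], the extended double Ohno relation [HSS] and the confluence relations [H]. Bachmann, Kanno and Maesaka [BKM] obtained a large family for the closely related multiple Eisenstein series. None of these families is known to give all relations.

Okounkov's conjecture [O] (see also [BKM]) predicts
$$\sum_k D_kx^k\overset{?}{=}\frac1{1-x^2-x^3-x^4-x^5+x^8+x^9+x^{10}+x^{11}+x^{12}}. \tag{1}$$
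It was stated for indices with all entries at least 2. The following theorem shows that this restriction does not change $Z_{\le k}$.

**Theorem** (Hirose–Maesaka–Watanabe [HMW, Theorem 1.1]). *Every $\bar\zeta(\mathbf k)$ is an explicit $\mathbb Z$-linear combination of values $\bar\zeta(\mathbf l)$ with all $l_i\ge2$ and $|\mathbf l|\le|\mathbf k|$.*

The weight inequality is immediate from the recursion that defines their combination. The theorem bounds $D_k$ by a Fibonacci number, of order $1.618^k$. This is the best proved growth rate that I know of, and I know of no earlier exponential lower bound.

Bachmann and Kanno [BK] proved that multiple Eisenstein series form an $\mathfrak{sl}_2$-algebra, graded by weight. They identified it with the associated graded algebra of $q$MZVs.

### New results

Let $H=\mathbb C\langle e_2,e_3,\dots\rangle=\bigoplus H_k$, where $e_k$ has weight $k$, and write $e_{\mathbf k}=e_{k_1}\cdots e_{k_r}$. Let $G$ be the linear map sending $e_{\mathbf k}$ to the multiple Eisenstein series $G_{\mathbf k}(\tau)$, a power series in $q=e^{2\pi i\tau}$. Put $\mathcal E=G(H)$ and $\mathcal E_k=G(H_k)$. Let $\mathcal M=\bigoplus\mathcal M_k=\mathbb C[G_4,G_6]$ be the ring of modular forms for $SL_2(\mathbb Z)$, and set
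$$\Omega=\{2\}\cup\{3,5,7,9,\dots\}.$$

In §2 we define, by explicit formulas,

- elements $W(\mathbf k)\in H$ with $\bar\zeta(\mathbf k)=G(W(\mathbf k))$, and
- linear maps $\partial_j:H_k\to H_{k-j}$ for $j\in\Omega$.

For a possibly empty sequence $u=(j_1,\dots,j_s)$ in $\Omega$, put $\partial_u=\partial_{j_s}\cdots\partial_{j_1}$ and $|u|=\sum j_i$.

**Theorem A (all relations).**

1. *The $\partial_j$ induce derivations of $\mathcal E$, and their common kernel is $\mathcal M$.*
2. *Given finitely many $c_{\mathbf k}\in\mathbb C$, write $\sum c_{\mathbf k}W(\mathbf k)=\sum_n w_n$ with $w_n\in H_n$. Then $\sum c_{\mathbf k}\bar\zeta(\mathbf k)=0$ if and only if*
$$[q^i]\,G(\partial_uw_n)=0\qquad\text{for all } n,\quad |u|\le n,\quad 0\le i<\dim\mathcal M_{n-|u|}. \tag{2}$$

Let $\mathcal B$ be the set of indices, including $\emptyset$, with entries in $\Omega$ in which every odd entry, except possibly the last odd one, has the form $2^a+1$. It contains all indices with entries in $\{2,3,5,9,17,\dots\}$, and in particular Hoffman's indices, whose entries lie in $\{2,3\}$.

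**Theorem B (independence and dimension).** *The $\bar\zeta(\mathbf k)$ with $\mathbf k\in\mathcal B$ are linearly independent over $\mathbb C(q,G_4,G_6)$. Coefficientwise,*
$$\frac{\sum_{\mathbf k\in\mathcal B}x^{|\mathbf k|}}{(1-x^4)(1-x^6)}\le\sum_k D_kx^k\le\frac1{1-x^2-x^3-x^4-x^5+x^8+x^9+x^{10}+x^{11}-x^{12}}. \tag{3}$$
*There are constants $c,C>0$ such that, for all $k\ge2$,*
$$c\cdot1.448^k\le\dim Z_k\le\dim Z_{\le k}\le C\cdot1.491^k .$$
*The upper bound in (3) is attained for $k\le11$.*

The upper bound in (3) differs from the conjecture (1) only in the sign of $x^{12}$.

The Ohno–Zagier relation shows that the sums of $q$MZVs of fixed weight, depth and height lie in $R=\mathbb Q[\bar\zeta(2),\bar\zeta(3),\dots]$. The next theorem finds all combinations with this property.

**Theorem C (completion of the Ohno–Zagier relation).** *A $\mathbb Q$-linear combination $f$ of $q$MZVs lies in $R$ if and only if*
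$$(\partial_i\partial_j-\partial_j\partial_i)\,\partial_uf=0\qquad\text{for all } i,j\in\Omega\text{ and all }u. \tag{4}$$
*The series $\bar\zeta(2),\bar\zeta(4),\bar\zeta(6)$ and $\bar\zeta(3),\bar\zeta(5),\bar\zeta(7),\dots$ generate $R$ and are algebraically independent over $\mathbb C(q)$.*

Theorem A describes the space of relations by equations, whose coefficients involve $2\pi i$ and ordinary multiple zeta values. It does not show that any of the families above spans this space. Conjecture (1) is not proved here in general.

### Method and credit

A multiple Eisenstein series depends on an ordering of a lattice. We rotate the ordering through all angles and show that the resulting variation has exactly two parts. There is a smooth part, governed by $\partial_2$, and there are jumps at the rational directions, governed by $\partial_3,\partial_5,\dots$.

The comparison of different lattice orders is the main tool of [BK]. The grading of $\mathcal E$ and the fact that $\partial_2$ is well defined on $\mathcal E$ are results of that paper, which we reprove. A Lie algebra with generators in weights $2,3,5,7,\dots$ was predicted in [BKM]. The scheme of a kernel theorem followed by a 2-adic matrix argument is modelled on Brown [Bro], although we use no motives. The Fourier expansion in §2 is known [GKZ, Bo, BT]. Its link with the Goncharov coproduct was recently used to prove a 2-3-2 formula for multiple Eisenstein series [X].

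Apart from classical facts on modular forms, the only result we assume is the theorem of [HMW]. It is needed only for indices that contain a 1.

## 2. The operators

Let $\widehat H$ be the completion of $H$ by weight. Pair it bilinearly with $H$ so that the words are orthonormal. A continuous operator $A$ on $\widehat H$ that does not lower weight has a transpose $A^t$ on $H$. The *length* of a word is its number of letters. Limits in $\widehat H$ are taken coefficientwise. In a product over an ordered set, larger elements stand further to the left.

Put
$$a(z)=1+\sum_{k\ge2}z^{-k}e_k,\qquad \Phi=\prod_{n>0}a(n),\qquad T(z)=\prod_{n\in\mathbb Z}a(z+n),$$
and $\Psi_k(z)=\sum_{n\in\mathbb Z}(z+n)^{-k}$ for $k\ge2$. All these sums converge absolutely, and $\langle\Phi,e_{\mathbf k}\rangle=\zeta(\mathbf k)$. Define the Laurent coefficients at $z=0$
$$\varphi_k=[z^{-k}]\ \Big(\prod_{n>0}a(z+n)\Big)\,a(z)\,\Big(\prod_{n<0}a(z+n)\Big). \tag{5}$$
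The outer factors are holomorphic at $0$. By the binomial theorem, their Taylor coefficients are given by multiple zeta values. For $k\ge2$, the series $\varphi_k-e_k$ involves only words of length at least $2$ and weight at least $k+2$.

**Lemma 1** (Bouillot [Bo]). $T(z)=1+\sum_{k\ge2}\Psi_k(z)\varphi_k$.

*Proof.* Each coefficient of $T(z)-1$ is meromorphic and 1-periodic, has poles only at integers, and tends to $0$ uniformly as $|\operatorname{Im}z|\to\infty$. Hence each coefficient of
$$T(z)-1-\pi\cot(\pi z)\varphi_1-\sum_{k\ge2}\Psi_k(z)\varphi_k$$
is entire and bounded, and so is constant. The limits at $\pm i\infty$ are $\pm\pi i\varphi_1$. Thus both $\varphi_1$ and the constant vanish. ∎

Let $\varphi$ and $\varepsilon$ be the continuous algebra automorphisms of $\widehat H$ given by $\varphi(e_k)=\varphi_k$ and $\varepsilon(e_k)=(-1)^ke_k$. Define linear operators
$$U(X)=\varphi(X)\,\Phi,\qquad J=\varepsilon U\varepsilon U^{-1}.$$
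Both $U-1$ and $J-1$ raise weight by at least 2 and length by at least 1. Since $\varepsilon J\varepsilon=J^{-1}$, the operator $\log J$ has homogeneous components of odd degree only.

**Definition.** Define $\sigma_j:H_k\to H_{k+j}$ for $j\in\Omega$ by
$$\sigma_2(X)=e_2X,\qquad \log J=-2\sum_{j\ge3\text{ odd}}\zeta(j)\,\sigma_j .$$
Put $\partial_j=\sigma_j^t$.

### Multiple Eisenstein series

For $\operatorname{Im}z>0$ we have the Lipschitz formula
$$\Psi_k(z)=\frac{(-2\pi i)^k}{(k-1)!}\sum_{d\ge1}d^{k-1}e^{2\pi idz}. \tag{6}$$
So the following products converge for $\operatorname{Im}\tau>0$, and their coefficients are holomorphic in $|q|<1$:
$$\mathbf g(\tau)=\prod_{m>0}\Big(1+\sum_{k\ge2}\Psi_k(m\tau)e_k\Big),\qquad \mathbf G(\tau)=\Big(\prod_{m>0}T(m\tau)\Big)\Phi .$$
Lemma 1 gives $\mathbf G=U\mathbf g$. We set $G(w;\tau)=\langle\mathbf G(\tau),w\rangle$. Thus
$$G_{\mathbf k}(\tau)=\sum_{\lambda_1>\dots>\lambda_r>0}\lambda_1^{-k_1}\cdots\lambda_r^{-k_r}.$$
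Here the points $\lambda=m\tau+n$ are ordered lexicographically by $(m,n)$. One sums over the rows $m\le M$ and then lets $M\to\infty$.

Let $\mathbf G^-$ be the same series for the lexicographic order by $(m,-n)$. Since $\varepsilon a(z)=a(-z)$, it is obtained by replacing $\Phi$ with $\varepsilon\Phi$ and $T(z)$ with
$$\varepsilon T(-z)=\varepsilon\varphi\varepsilon\Big(1+\sum_k\Psi_k(z)e_k\Big).$$
Therefore
$$\mathbf G^-=\varepsilon U\varepsilon\,\mathbf g=J\,\mathbf G. \tag{7}$$

Both $\mathbf G$ and $\mathbf G^-$ are limits of absolutely convergent sums over totally ordered sets. So both are multiplicative for the harmonic product on $H$, which has unit $1$ and satisfies
$$e_kw*e_lw'=e_k(w*e_lw')+e_l(e_kw*w')+e_{k+l}(w*w'). \tag{8}$$
In particular, $\mathcal E$ is an algebra.

### Passing to qMZVs

For $k\ge2$ define numbers $\beta_{k,l}$ by the polynomial identity
$$\binom d{k-1}=\sum_{l=2}^k\beta_{k,l}\,\frac{(-2\pi i)^l}{(l-1)!}\,d^{\,l-1}.$$
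Since $x^{k-1}(1-x)^{-k}=\sum_{d\ge1}\binom d{k-1}x^d$, formula (6) gives
$$\frac{q^{(k-1)m}}{(1-q^m)^{k}}=\sum_l\beta_{k,l}\Psi_l(m\tau).$$
Let $\beta$ be the algebra automorphism of $H$ with $\beta(e_k)=\sum_l\beta_{k,l}e_l$. If all $k_i\ge2$, put
$$W(\mathbf k)=(U^{-1})^t\beta(e_{\mathbf k})=(-2\pi i)^{-|\mathbf k|}e_{\mathbf k}+\text{terms of lower weight}. \tag{9}$$
Then $\bar\zeta(\mathbf k)=\langle\mathbf g,\beta e_{\mathbf k}\rangle=G(W(\mathbf k))$. If $\mathbf k$ contains a 1, define $W(\mathbf k)$ by first applying the formula of [HMW].

By the triangularity in (9),
$$\mathbb C+\mathbb C\cdot Z_{\le k}=\mathcal E_0+\dots+\mathcal E_k. \tag{10}$$

## 3. Rotating the lattice order

Fix $\tau$ and let $L=\mathbb Z\tau+\mathbb Z$. For $\lambda\in L\setminus\{0\}$ and $\theta\in\mathbb R$, put $\chi_\lambda(\theta)=1$ if $\arg\lambda\in[\theta,\theta+\pi)$ modulo $2\pi$, and $\chi_\lambda(\theta)=0$ otherwise. Put $\chi_0=0$. The rule
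$$\lambda>_\theta\mu\iff\chi_{\lambda-\mu}(\theta)=1$$
defines a translation-invariant total order on $L$. We call the arguments of nonzero lattice points *lattice directions*. They are dense in $\mathbb R$.

The $2\pi$-periodic functions of bounded variation form a Banach algebra with norm $\|f\|=\sup|f|+\operatorname{Var}_{[0,2\pi]}f$. Let $\mathcal P$ be the closed subalgebra generated by $1$ and the $\chi_\lambda$. Every $f\in\mathcal P$ is left-continuous, and its jumps $f(\theta+)-f(\theta)$ occur only at lattice directions. For every $C^1$ function $p$ and all $s<t$,
$$(pf)(t)-(pf)(s)=\int_s^tp'f\,d\theta+\sum_{s\le\theta<t}p(\theta)\big(f(\theta+)-f(\theta)\big). \tag{11}$$
Indeed, these assertions hold for polynomials in the $\chi_\lambda$, which are step functions, and they pass to limits in the norm.

Put
$$h(\theta)=G_2(\tau)+\frac{\pi}{2\operatorname{Im}\tau}\,(e^{-2i\theta}-1).$$
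Let $\gamma\in SL_2(\mathbb Z)$ have bottom row $(c,d)$, and let $v=c\tau+d$. The classical transformation law of $G_2=\frac{\pi^2}6E_2$ reads
$$v^{-2}G_2(\gamma\tau)=G_2(\tau)-\pi ic/v=h(\arg v). \tag{12}$$
Every lattice direction has the form $\arg v$ for such a $v$.

**Proposition 2.** *There are left-continuous functions $f_w(\theta)$, linear in $w\in H$, with the following properties.*

(a) *If $w\in H_k$, and $\gamma,v$ are as above with $\theta=\arg v$, then*
$$f_w(\theta)=v^{-k}G(w;\gamma\tau),\qquad f_w(\theta+)=v^{-k}G(J^tw;\gamma\tau).$$

(b) *For all $s<t$,*
$$f_w(t)-f_w(s)=\int_s^th'(\theta)f_{\partial_2w}(\theta)\,d\theta+\sum_{s\le\theta<t}\big(f_w(\theta+)-f_w(\theta)\big).$$

*Proof.* The terms $\lambda^{-2}e_2$ are not absolutely summable over $L$, so we factor them out of the product.

*Step 1: construction.* For $\mu\in L\setminus\{0\}$ put
$$S_\mu=-\mu^{-2}+\sum_{\lambda\ne0,-\mu}\chi_\lambda\cdot\big(\lambda^{-2}-(\lambda+\mu)^{-2}\big).$$
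We have $\|\chi_\lambda\|\le3$. The terms with $|\lambda|\le2|\mu|$ have total norm $O(\log(2+|\mu|))$. Each remaining term has norm $O(|\mu||\lambda|^{-3})$, and these add up to $O(1)$. Hence $S_\mu\in\mathcal P$ and $\|S_\mu\|=O(\log(2+|\mu|))$.

Put
$$B_\mu=\exp(-S_\mu e_2)\,\big(\exp(-\mu^{-2}e_2)\,a(\mu)-1\big)\,\exp(S_\mu e_2).$$
The middle factor has no terms of weight less than 3, and its coefficients in weight $n$ are constant multiples of $\mu^{-n}$. So each coefficient of $B_\mu$ in weight $n$ has norm $O(|\mu|^{-3}\log^n(2+|\mu|))$. This is summable over $L$. Therefore every coefficient of
$$F=1+\sum_{r\ge1}\ \sum_{\mu_1,\dots,\mu_r\ne0}\chi_{\mu_1-\mu_2}\cdots\chi_{\mu_{r-1}-\mu_r}\,\chi_{\mu_r}\,B_{\mu_1}\cdots B_{\mu_r}$$
converges absolutely in $\mathcal P$; only $r\le n/3$ contributes in weight $n$. Define
$$f_w=\langle\exp(he_2)F,\,w\rangle=\sum_{n\ge0}\frac{h^n}{n!}\,\langle F,\partial_2^nw\rangle .$$
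The last sum is finite. Applying (11) to each term proves (b).

*Step 2: the value at $\theta=\arg v$.* Write the points of $L$ as $v(m\gamma\tau+n)$. Then $>_\theta$, which we abbreviate to $>$, is the lexicographic order by $(m,n)$. Let $L_M$ be the set of positive points with $m\le M$. Note that $\sum_{\lambda\in L_M}|\lambda|^{-2}<\infty$.

If $\mu>0$ lies in row $m_0\le M$, then
$$\sum_{\lambda\in L_M}\big(\lambda^{-2}-(\lambda+\mu)^{-2}\big)=\sum_{0<\lambda\le\mu}\lambda^{-2}-v^{-2}\sum_{M<m\le M+m_0}\Psi_2(m\gamma\tau).$$
Letting $M\to\infty$ gives $S_\mu(\theta)=\sum_{0<\lambda<\mu}\lambda^{-2}$. By the definition of $B_\mu$,
$$a(\mu)=\exp\big((S_\mu+\mu^{-2})e_2\big)\,(1+B_\mu)\,\exp(-S_\mu e_2).$$
The ordered product therefore telescopes:
$$\prod_{\mu\in L_M}a(\mu)=\exp\Big(e_2\sum_{\lambda\in L_M}\lambda^{-2}\Big)\prod_{\mu\in L_M}\big(1+B_\mu(\theta)\big). \tag{13}$$
To justify this, first take a finite subset of $L_M$, and compute the sums $\sum_{0<\lambda<\mu}\lambda^{-2}$ inside that subset. Then exhaust $L_M$ and use dominated convergence.

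Pair (13) with $w$ and let $M\to\infty$. The left side tends to $v^{-k}G(w;\gamma\tau)$. By (12), the right side tends to $f_w(\theta)$.

*Step 3: the right limit.* The map $f\mapsto f(\theta+)$ is a continuous algebra homomorphism on $\mathcal P$. It sends $\chi_\lambda$ to the indicator of positivity for the lexicographic order by $(m,-n)$. Step 2 applies to this order without change, because the sums of $\lambda^{-2}$ over the rows, and over the half-row $m=0$, are the same. It gives $f_w(\theta+)=v^{-k}\langle\mathbf G^-(\gamma\tau),w\rangle$. Now use (7). ∎

The first assertion of the next lemma is due to [BK].

**Lemma 3.** *We have $\mathcal E=\bigoplus_k\mathcal E_k$. Elements of $\mathcal E$ that are linearly independent over $\mathbb C$ remain so over $\mathbb C(q)$.*

*Proof.* Choose a basis $G(w_{k,l})$ of each $\mathcal E_k$, with $w_{k,l}\in H_k$. Suppose that
$$\sum_{k\le n}\sum_lp_{k,l}(q)\,G(w_{k,l})=0$$
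with polynomials $p_{k,l}$. By induction on $n$, it suffices to show that all $p_{n,l}$ vanish.

Let $x\in\mathbb Q$. Choose $\gamma\in SL_2(\mathbb Z)$ with $\gamma\infty=x$ and bottom row $(c,d)$, where $c<0$. Put $\tau_N=\gamma(\tau-N)$ and $v_N=c(\tau-N)+d$. As the integer $N$ tends to $+\infty$, we have $\tau_N\to x$ and $|v_N|\to\infty$, and $\arg v_N\to0$ from below. By Proposition 2(a) and left-continuity,
$$v_N^{-k}G(w;\tau_N)\longrightarrow f_w(0)=G(w;\tau)\qquad(w\in H_k).$$
Evaluate the relation at $\tau_N$, divide by $v_N^n$ and let $N\to\infty$. We obtain $\sum_lp_{n,l}(e^{2\pi ix})\,G(w_{n,l};\tau)=0$ for every $\tau$. So each $p_{n,l}$ vanishes at all roots of unity, and is zero. ∎

Power series with rational coefficients have the same rank over $\mathbb Q$ as over $\mathbb C$. Hence (10) and Lemma 3 give
$$D_k=\dim_{\mathbb C}\mathcal E_k. \tag{14}$$

## 4. Proof of Theorem A

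Let $K=\ker G\subset H$. By Lemma 3, $K$ is a graded subspace.

**Proposition 4.** *For $w\in H_k$, we have $G(w)\in\mathcal M_k$ if and only if $\partial_jw\in K$ for all $j\in\Omega$. In particular, $\partial_jK\subset K$.*

*Proof.* The function $G(w)$ is holomorphic in $|q|<1$. By Proposition 2(a), it lies in $\mathcal M_k$ exactly when, for every $\tau$, the function $f_w$ takes the same value at all lattice directions. By density and left-continuity, this means that $f_w$ is constant.

Suppose that $G(w)\in\mathcal M_k$. Then $f_w$ has no jump at $0$ for any $\tau$, so
$$(J^t-1)w\in K. \tag{15}$$
Also, Proposition 2(b) gives $\int_s^0h'f_{\partial_2w}\,d\theta=0$ for all $s<0$. Divide by $s$ and let $s\to0$. Since $h'(0)\ne0$, we get $f_{\partial_2w}(0)=0$ for every $\tau$. Thus $\partial_2w\in K$.

Statement (15) applies in particular to every homogeneous element of $K$, so $(J^t-1)K\subset K$. Consequently $(J^t-1)^nw\in K$ for all $n\ge1$. The series for $(\log J)^tw$ is a finite combination of these elements, so
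$$\sum_{j\ge3\text{ odd}}\zeta(j)\,\partial_jw\in K.$$
The summands have different weights, and $K$ is graded. Hence each $\partial_jw$ lies in $K$. This proves one implication, and also $\partial_jK\subset K$.

Conversely, suppose that $\partial_jw\in K$ for all $j\in\Omega$. Since
$$J^t=\exp\Big(-2\sum_{j\ge3\text{ odd}}\zeta(j)\partial_j\Big)$$
and $K$ is stable under the $\partial_j$, statement (15) holds. By Proposition 2(a), all jumps of $f_w$ vanish. The function $f_{\partial_2w}$ vanishes at all lattice directions, and so everywhere. By Proposition 2(b), $f_w$ is constant. ∎

*Proof of Theorem A(1).* By Proposition 4, the $\partial_j$ act on $\mathcal E=H/K$ with common kernel $\mathcal M$. It remains to show that they are derivations.

The map $\partial_2$ deletes an initial $e_2$ and kills all other words. It is a derivation for (8), because $k+l\ne2$ there.

By (7), $J^t$ induces the map $G(w)\mapsto\langle\mathbf G^-,w\rangle$ on $\mathcal E$. This is an algebra homomorphism, and it is the identity plus an operator that lowers weight. Its logarithm is therefore a derivation. Since $\mathcal E$ is a graded algebra, each homogeneous component $-2\zeta(j)\partial_j$ is a derivation too. ∎

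*Proof of Theorem A(2).* By Lemma 3, the relation holds exactly when $w_n\in K$ for all $n$. In that case $\partial_uw_n\in K$ for all $u$, which gives (2).

Conversely, we show by induction on $n$ that any $w\in H_n$ satisfying the equations (2) lies in $K$. The equations for $w$ include those for each $\partial_jw$. So $\partial_jw\in K$ by induction, and $G(w)\in\mathcal M_n$ by Proposition 4. The equations with $u=\emptyset$ say that the first $\dim\mathcal M_n$ Fourier coefficients of $G(w)$ vanish. A modular form of level one with this property is zero. ∎

## 5. Proof of Theorem B

### The upper bound

By (14) and the proof just given, $D_n$ is at most the number of equations (2) in weight $n$. The generating series of these numbers is
$$\frac1{(1-x^4)(1-x^6)}\cdot\frac1{1-x^2-\dfrac{x^3}{1-x^2}} ,$$
which equals the right side of (3). Its radius of convergence is the root $0.67104\ldots$ of $(1-x^2)^2=x^3$. This exceeds $1/1.491$, so $\dim Z_{\le k}=O(1.491^k)$.

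### The leading part of the operators

Each $\sigma_j$ raises length by at least one. Let $\bar\sigma_j$ be the part that raises it by exactly one. Thus $\bar\sigma_2(X)=e_2X$. For odd $j$ we obtain a form of the linearized Ihara action.

**Lemma 5.** *For odd $j\ge3$ we have $\bar\sigma_j(X)=d_j(X)+Xe_j$, where $d_j$ is the derivation for concatenation given by*
$$d_j(e_k)=\sum_{i=2}^j(-1)^{i+1}\binom{j-1}{i-1}\,[e_i,e_{k+j-i}]. \tag{16}$$

*Proof.* Let $U_1$ be the part of $U$ that raises length by exactly one. The corresponding part of $\log J$ is $\varepsilon U_1\varepsilon-U_1$. So $\zeta(j)\bar\sigma_j$ is the component of $U_1$ that raises weight by $j$.

We have $U_1(X)=d(X)+X\sum_{i\ge2}\zeta(i)e_i$, where $d$ is the derivation sending $e_k$ to the length-two part of $\varphi_k$. Insert into (5) the expansions
$$\sum_{n>0}(z+n)^{-i}=\sum_{s\ge0}(-1)^s\binom{i+s-1}{i-1}\zeta(i+s)z^s,$$
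$$\sum_{n>0}(z-n)^{-i}=(-1)^i\sum_{s\ge0}\binom{i+s-1}{i-1}\zeta(i+s)z^s.$$
This gives
$$d(e_k)=\sum_{i\ge2,\ s\ge0}\binom{i+s-1}{i-1}\zeta(i+s)\big((-1)^se_ie_{k+s}+(-1)^ie_{k+s}e_i\big).$$
The terms with $i+s=j$ add up to $\zeta(j)d_j(e_k)$. ∎

In particular, the $\bar\sigma_j$ have integer matrices.

**Lemma 6.** *Let $u=(j_1,\dots,j_s)\in\mathcal B$, and let $\mathbf k$ have entries in $\Omega$. Then $\langle\bar\sigma_{j_1}\cdots\bar\sigma_{j_s}1,e_{\mathbf k}\rangle$ is odd if $\mathbf k=u$, and even otherwise.*

*Proof.* Suppose that $j=2^a+1$ with $a\ge1$. Then $\binom{j-1}{i-1}$ is even for $2\le i<j$. So $d_j(X)\equiv[e_j,X]$ modulo 2, and
$$\bar\sigma_j(X)\equiv e_jX\pmod 2 \tag{17}$$
for every $X$ with integer coefficients. This also holds for $j=2$.

If $u$ has no odd entry, the lemma is clear. Otherwise write $u=(u',j,2,\dots,2)$, with $j$ odd and $m\ge0$ final twos. Every entry of $u'$ satisfies (17).

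Take $k=2$ in (16). The term $i=j$ is $[e_j,e_2]$. The term $i=2$ has the even coefficient $-(j-1)$. In every other term, one of the two subscripts is even and at least 4. Hence, modulo 2,
$$\bar\sigma_j(e_2^m)\equiv e_je_2^m+(\text{words containing a letter }e_l\text{ with }l\notin\Omega).$$
Now apply (17) for the entries of $u'$. ∎

### Linear independence

Fix $n$. For $u,\mathbf k\in\mathcal B$ of weight $n$, put
$$A_n(u,\mathbf k)=\partial_ue_{\mathbf k}=\langle\sigma_{j_1}\cdots\sigma_{j_s}1,\,e_{\mathbf k}\rangle\in\mathbb C.$$
This entry vanishes when $\mathbf k$ is shorter than $u$, so $A_n$ is block triangular with respect to length. In the diagonal blocks we may replace each $\sigma_j$ by $\bar\sigma_j$. By Lemma 6, these blocks are integer matrices congruent to the identity modulo 2. Hence $A_n$ is invertible.

For each $\mathbf k\in\mathcal B$ choose any element
$$y_{\mathbf k}\in G_{\mathbf k}+\sum_{l<|\mathbf k|}\mathcal E_l.$$
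We claim that the $y_{\mathbf k}$ are linearly independent over $\mathcal M$. Suppose that $\sum p_{\mathbf k}y_{\mathbf k}=0$ with $p_{\mathbf k}\in\mathcal M$ not all zero. Let $n$ be the largest weight of an index with $p_{\mathbf k}\ne0$. For $u\in\mathcal B$ of weight $n$, the operator $\partial_u$ is $\mathcal M$-linear by Theorem A(1), and it kills $\mathcal E_l$ for $l<n$. Applying it gives
$$\sum_{|\mathbf k|=n}A_n(u,\mathbf k)\,p_{\mathbf k}=0$$
for all such $u$. This contradicts the invertibility of $A_n$.

The choice $y_{\mathbf k}=G_{\mathbf k}$, together with (14), proves the lower bound in (3).

By (9) we may also choose $y_{\mathbf k}=(-2\pi i)^{|\mathbf k|}\bar\zeta(\mathbf k)$. So the products $G_4^aG_6^b\,\bar\zeta(\mathbf k)$ with $\mathbf k\in\mathcal B$ are linearly independent over $\mathbb C$. By Lemma 3 they are linearly independent over $\mathbb C(q)$. This is the first assertion of Theorem B.

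In particular, $\dim Z_k$ is at least the number $c_k$ of compositions of $k$ into parts $2,3,5,9,17$. We have $c_k>0$ for $k\ge2$, and
$$c_k=c_{k-2}+c_{k-3}+c_{k-5}+c_{k-9}+c_{k-17}.$$
At $x=1/1.448$ we have $x^2+x^3+x^5+x^9+x^{17}>1$. Induction gives $c_k\ge c\cdot1.448^k$ for some $c>0$.

### Equality up to weight 11

The only index of weight at most 11 that has entries in $\Omega$ and does not lie in $\mathcal B$ is $(7,3)$. Adjoin it to $\mathcal B$. This changes just one diagonal block, the one indexed by $(3,7),(5,5),(7,3)$. By (16), the new block is
$$\begin{pmatrix}1&0&0\\6&1&-6\\15&0&-14\end{pmatrix},$$
which is invertible. So the independence proof applies to the enlarged set, and the resulting lower bound equals the upper bound for $k\le11$. ∎

## 6. Proof of Theorem C

By (9), $\bar\zeta(n)$ is a nonzero multiple of $G_n$ plus a linear combination of $1,G_2,\dots,G_{n-1}$. Here we use that $(U^{-1})^t$ does not increase length. For even $n\ge4$ we have $G_n\in\mathcal M$. So the complex span of $R$ is
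$$R_{\mathbb C}=\mathcal M[\,G_j:j\in\Omega\,].$$

Each $\sigma_i$ raises length, and $\bar\sigma_i(1)=e_i$. Hence, for $i,j\in\Omega$, we have $\partial_iG_j=1$ if $i=j$, and $\partial_iG_j=0$ otherwise. By Theorem A(1), $\partial_i$ acts on polynomial expressions in the $G_j$ over $\mathcal M$ as the partial derivative with respect to $G_i$. Differentiating a relation of minimal degree shows that the $G_j$ with $j\in\Omega$ are algebraically independent over $\mathcal M$.

Thus the $G_n$ with $n\in\Omega\cup\{4,6\}$ are algebraically independent over $\mathbb C$, and by Lemma 3 over $\mathbb C(q)$. The corresponding $\bar\zeta(n)$ are obtained from them by a triangular polynomial change of variables. So they too are algebraically independent and generate $R_{\mathbb C}$. Since they have rational coefficients, they generate $R$ over $\mathbb Q$.

Partial derivatives commute, so every element of $R_{\mathbb C}$ satisfies (4).

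Conversely, let $f\in\mathcal E_0+\dots+\mathcal E_k$ satisfy (4). We show that $f\in R_{\mathbb C}$ by induction on $k$; the case $k\le1$ is trivial. Each $\partial_jf$ satisfies (4), so it lies in $R_{\mathbb C}$. Only finitely many of these elements are nonzero. By (4) with $u=\emptyset$, the polynomial 1-form
$$\sum_{j\in\Omega}(\partial_jf)\,dG_j$$
over $\mathcal M$ is closed. The polynomial Poincaré lemma gives $p\in R_{\mathbb C}$ with $\partial_jp=\partial_jf$ for all $j\in\Omega$. By Theorem A(1), $f-p\in\mathcal M$, so $f\in R_{\mathbb C}$.

Finally, a series with rational coefficients that lies in $R_{\mathbb C}$ lies in $R$. ∎

## 7. Two illustrations

**A relation in weight 6.** Let $w=6e_3e_3-3e_4e_2-e_6$. Clearly $\partial_2w=0$, and $\partial_5w\in H_1=0$. Lemma 5 gives
$$\bar\sigma_3(e_3)=e_3e_3+2e_4e_2-2e_2e_4,$$
so $\partial_3w=(6-6)e_3=0$. Hence $G(w)\in\mathcal M_6$. Its constant term is $6\zeta(3,3)-3\zeta(4,2)-\zeta(6)=0$. We recover the known relation $6G_{3,3}-3G_{4,2}=G_6$.

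**The computations of Okuda and Takeyama.** Theorem B gives, without machine calculation,
$$\dim Z_{\le k}=1,\ 2,\ 4,\ 7,\ 11,\ 18,\ 27,\ 42,\ 63,\ 95\qquad(k=2,\dots,11).$$
The first nine numbers are the ranks of the truncated coefficient matrices computed in [OT, §3], where they appear as lower bounds.

Their matrix for $Z_{\le9}$ uses the coefficients up to $q^{135}$ and has rank 42. So these coefficients determine an element of $Z_{\le9}$. They checked their conjectural identity of weight 9 up to $q^{269}$. Their computation and Theorem B therefore prove that identity.
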